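\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vx}{\mathbf x}
\newcommand{\vX}{\mathbf X}
\newcommand{\vy}{\mathbf y}
\newcommand{\vY}{\mathbf Y}
\newcommand{\vv}{\mathbf v}
\newcommand{\vs}{\mathbf s}
\newcommand{\vm}{\mathbf m}
\newcommand{\vp}{\mathbf p}
\newcommand{\vw}{\mathbf w}

\begin{document}
\title{Linear-Time Codes with an Order-Optimal Error Exponent for Channels with Insertions, Deletions, and Substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct codes for channels that replace each input letter by an independent random string whose length has exponential tails. This class contains every insertion deletion substitution channel. At block length $N$ and rate $\eps$ below capacity, the codes have error probability at most $2\cdot2^{-c\eps^2N}$, where $c>0$ depends only on the channel. For fixed $\eps$, they are encoded and decoded in linear time. If every letter can be deleted, we prove that no code does better, up to constants. In particular, the second-order term in the optimal code size of the deletion channel has order $\sqrt N$. A variant based on polar codes comes within $\eps$ of the information rate of any hidden-Markov input, with block length and complexity polynomial in $1/\eps$ and in the number of states.
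\end{abstract}

\section{Introduction}
When a receiver loses track of timing, symbols are dropped or added as well as corrupted. The standard model is due to Dobrushin~\cite{Dob}: each input letter is independently replaced by a random string, and the receiver sees the concatenation. The deletion channel and the insertion deletion substitution (IDS) channel are the main examples. Their capacity $C$ is unknown in general. One can still ask for efficient codes of rate $C-\eps$, and ask how small their error probability can be.

Tal, Pfister, Fazeli, and Vardy~\cite{TPFV} approached the capacity of the deletion channel by cutting a polar codeword into blocks separated by guard bands. Pfister and Tal~\cite{PT} extended this to binary IDS channels in which each input bit is favored at the output. For a regular hidden-Markov input and $0<\nu'<\nu\le1/3$, their codes of length $N$ approach the information rate with decoding complexity $O(N^{1+3\nu})$ and error probability $2^{-N^{\nu'}}$. For the deletion channel, Arava and Tal~\cite{AT} improved the cube root to a square root.

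Concatenated codes do better asymptotically. Following Rubinstein~\cite{Rub}, Pernice, Li, and Wootters~\cite{PLW} obtained linear-time encoding, decoding in time $N\,\mathrm{polylog}\,N$, and error probability $2^{-\Omega(N)}$ at any fixed rate below capacity. They treat repeat channels and outline an extension to certain IDS channels. Con and Ribeiro~\cite{CR} carried their method over to runlength-dependent deletions. The result of~\cite{PLW} is the strongest that we know for our setting, and it does not say how the exponent depends on $\eps$. Finite-length bounds are evaluated numerically in~\cite{MD}, but we know of no determination of the order of the exponent near capacity, even for inefficient codes.

In this paper we determine that order and attain it in linear time. The main obstacle is that the optimal input is unknown, and its information density is not a sum of independent terms. We rely only on the independence of the noise, through reverse hypercontractivity~\cite{MOS}. Liu, van Handel, and Verd\'u~\cite{LVV} use this inequality for converses, by dominating an operator that resamples the noise by one that does not depend on the input. We borrow their idea, and use it for achievability as well. The new difficulty is that the decoder does not know which output symbols came from which letter. We show that a process of random edits can nevertheless imitate the resampling, at a cost linear in the resampling probability.

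The resulting short codes are combined by the multilevel concatenation of Blokh and Zyablov~\cite{BZ}, with the outer codes of Guruswami and Indyk~\cite{GI}, as in~\cite{WL} for memoryless channels. We keep guard bands as in~\cite{TPFV,PT}, but fill them with random markers, which removes the assumption that the input is favored at the output. As in~\cite{PLW}, blocks are put back in place using synchronization strings~\cite{HS}. We give a linear-time algorithm for this step, in place of the near-linear one of~\cite{HRS}.

In the following theorems, $W$ is a Dobrushin channel as defined in Section~\ref{sec:dob}, with capacity $C>0$. Running times refer to a RAM with words of $\Theta(\log N)$ bits.

\begin{theo}\label{th:main}
There is a constant $c=c(W)>0$ such that, for every $0<\eps\le C$ and every $N$, there is a code of length $N$, rate at least $C-\eps$, and maximal error probability at most $2\cdot2^{-c\eps^2N}$. Its encoder and decoder are deterministic and run in time $O_{W,\eps}(N)$. Given tables that depend only on $W$ and $\eps$, the code is constructed in deterministic polynomial time.
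\end{theo}

\begin{theo}\label{th:conv}
Suppose that every input letter is deleted with positive probability. There is a constant $c'=c'(W)>0$ such that, for all $N\ge N_0(W)$ and $0<\eps\le C/4$, every code of length $N$ and rate at least $C-\eps$ has average error probability at least $c'\,2^{-\eps^2N/c'}$.
\end{theo}

Theorem~\ref{th:conv} covers every IDS channel with deletions. For such a channel, a small fixed error probability $\delta$, and large $N$, the two theorems show that the best code carries $NC-\Theta(\sqrt{N\log(1/\delta)})$ bits.

The running time in Theorem~\ref{th:main} hides a constant that is exponential in a power of $1/\eps$. In the hidden-Markov setting of~\cite{PT}, this dependence can be made polynomial.

\begin{theo}\label{th:polar}
Suppose that $W$ has finite support and rational probabilities. There are a constant $A=A(W)$ and a randomized algorithm with the following property. Its input is a stationary hidden-Markov process with $S$ states and rational parameters, a gap $0<\eps\le1/2$, and a length $N\ge\Lambda\triangleq(\log(SN)/\eps)^A$. Let $I$ be the information rate of the process over $W$. After $(SN)^{O(1)}$ arithmetic operations, the algorithm outputs, with probability at least $0.9$, a code of length $N$, rate at least $I-\eps$, and average error probability at most $2^{-N/\Lambda}$. Encoding and decoding take $N(S\Lambda)^{O(1)}$ arithmetic operations.
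\end{theo}

For a fixed process and small $\nu>0$, this gives rate $I-N^{-\nu}$, error probability $2^{-N^{1-O(\nu)}}$, and complexity $N^{1+O(\nu)}$. We do not obtain complexity polynomial in $1/\eps$ at rate $C-\eps$, because the inputs known to reach that rate have exponentially many states. We also do not find the best constant $c$, or cover the heavy-tailed repeat channels allowed in~\cite{PLW}.

Section~\ref{sec:ch} defines the channel and derives a decoding metric from random edits. Sections~\ref{sec:enc} and~\ref{sec:dec} describe encoding and decoding, and prove Theorem~\ref{th:main}. Sections~\ref{sec:conv} and~\ref{sec:polar} prove Theorems~\ref{th:conv} and~\ref{th:polar}. Three lemmas are proved in the Appendix. Logarithms are to base two. Unless stated otherwise, the positive constants $c_i$ and $A_i$, and all implied constants, depend only on $W$.

\section{Channel Models}\label{sec:ch}
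\subsection{Dobrushin Channels}\label{sec:dob}
Let $\cX$ and $\cY$ be finite alphabets. Let $\cY^*$ be the set of finite strings over $\cY$, including the empty string $\varnothing$. A Dobrushin channel is a family of distributions $W(\cdot|x)$ on $\cY^*$, indexed by $x\in\cX$. On input $\vx\in\cX^n$, it draws independent strings $Z_i\sim W(\cdot|x_i)$ and outputs their concatenation $\vY=Z_1\odot\cdots\odot Z_n$. We write $W_n(\cdot|\vx)$ for the law of $\vY$. For example, the binary IDS channel of~\cite{PT} deletes a bit, flips it, or prepends a random bit to it, with given probabilities.

We assume throughout that there are $a>0$ and $p<1$ such that, for every $x\in\cX$,
\begin{equation}\label{eq:ass}
\sum_z W(z|x)2^{a|z|}\le2,\qquad W(\varnothing|x)\le p .
\end{equation}
The first condition says that output lengths have exponential tails. The second only excludes letters that are always deleted.

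Fix an integer $B\ge\max\{1,2/a\}$ and put $\beta=(1-p)/2$. For any input of length $k$ and any $k'\ge k$, the inequalities of Markov and Hoeffding give
\begin{equation}\label{eq:len}
\Pr(|\vY|>Bk')\le2^{-k'},\qquad \Pr(|\vY|<\beta k)\le2^{-\beta^2k}.
\end{equation}

Let $C_n$ be the maximum of $I(\vX;\vY)$ over input distributions on $\cX^n$, and let $\mu_n$ attain it. The capacity is $C=\lim C_n/n$~\cite{Dob}, and
\begin{equation}\label{eq:Cn}
nC\le C_n\le nC+O(\log(n+2)).
\end{equation}
The left inequality holds because $C_n$ is subadditive. For the right one, send $k$ independent blocks with law $\mu_n$. Revealing the lengths of their outputs shows that $C_{kn}\ge k(C_n-H(|\vY|))$. Now use $H(|\vY|)=O(\log(n+2))$ and let $k\to\infty$.

\subsection{Resampling and Random Editing}
Fix an input $\vx\in\cX^n$ and $0<\theta<1$. For a function $F$ of $Z=(Z_1,\dots,Z_n)$, let $T_\theta F(Z)$ be the expected value of $F$ after each $Z_i$ is independently replaced, with probability $\theta$, by a fresh draw from $W(\cdot|x_i)$. A function of $\vY$ is regarded as a function of $Z$.

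We need two cases of the reverse hypercontractive inequality of Mossel, Oleszkiewicz, and Sen~\cite{MOS}. They say that $T_\theta F$ is seldom small.

\begin{lemm}\label{lem:rhc}
Let $r=\theta/(1-\theta)$. For every bounded $F>0$ and every event $D$ of positive probability,
\begin{align}
\E[(T_\theta F)^{-r}]&\le2^{-r\,\E\log F},\label{eq:rhc1}\\
\E\log T_\theta1_D&\ge\theta^{-1}\log\Pr(D).\label{eq:rhc2}
\end{align}
\end{lemm}
\begin{IEEEproof}
See the Appendix, which gives a short proof for completeness.
\end{IEEEproof}

The decoder cannot apply $T_\theta$, since it knows neither $\vx$ nor the boundaries between the $Z_i$. The next lemma provides a substitute that acts on $\vY$ alone. For a channel $R$ from $\cY^*$ to $\cY^*$, write $Rf(\vy)=\sum_{\vy'}R(\vy'|\vy)f(\vy')$.

\begin{lemm}\label{lem:edit}
There are $0<\theta_0\le1/2$ and $\kappa>0$, depending only on $|\cX|$, $a$, and $p$, for which the following holds. For every $\theta\le\theta_0$ there is a channel $R_\theta$ from $\cY^*$ to $\cY^*$ such that, for every $n\ge1$ and $\vx\in\cX^n$, some function $\Gamma$ of $Z$ satisfies $\E\Gamma\le2^{\kappa\theta n}$ and
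\begin{equation}\label{eq:edit}
\bigl(T_\theta\sqrt f\,(Z)\bigr)^2\le\Gamma(Z)\cdot R_\theta f(\vY)
\end{equation}
for all bounded $f:\cY^*\to[0,\infty)$.
\end{lemm}
\begin{IEEEproof}
See the Appendix.
\end{IEEEproof}

\subsection{A Decoding Metric}
Applying $R_\theta$ to the likelihood ratio gives a metric with a quadratic random-coding exponent at every block length.

\begin{lemm}\label{lem:metric}
There is a constant $c_0$ such that, for every $n$ and $0<\Delta\le C$, some function $g:\cX^n\times\cY^*\to[0,\infty)$ satisfies
\begin{align}
&\E\,g(\vX,\vy)\le1\quad\text{for every fixed }\vy\in\cY^*,\label{eq:g1}\\
&\E\min\{1,\,2^{n(C-\Delta)}/g(\vX,\vY)\}\le2^{-c_0\Delta^2n}.\label{eq:g2}
\end{align}
Here $\vX\sim\mu_n$ and $\vY$ is the corresponding output.
\end{lemm}
\begin{IEEEproof}
Let $Q$ be the law of $\vY$. For $\vx$ in the support of $\mu_n$, put $f_\vx=W_n(\cdot|\vx)/Q$, with $0/0=0$. This function is bounded by $1/\mu_n(\vx)$. The optimality condition for $\mu_n$~\cite[Sec.~4.5]{Gal} gives $\E[\log f_\vx(\vY)\mid\vX=\vx]=C_n$.

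Put $\rho=\Delta/(8\kappa)$, first enlarging $\kappa$ so that $C/(2\kappa)\le\theta_0$. Put $\theta=4\rho/(1+4\rho)$, so that $r=4\rho$ in Lemma~\ref{lem:rhc}. Define $g(\vx,\cdot)=R_\theta f_\vx$ on the support of $\mu_n$, and $g=0$ elsewhere. Since $\sum_\vx\mu_n(\vx)f_\vx\le1$ everywhere, \eqref{eq:g1} holds.

Condition on $\vX=\vx$. By \eqref{eq:edit} and the Cauchy--Schwarz inequality,
\[
\E[g(\vx,\vY)^{-\rho}]\le\bigl(\E\Gamma^{2\rho}\bigr)^{1/2}\Bigl(\E\bigl(T_\theta\sqrt{f_\vx}\bigr)^{-4\rho}\Bigr)^{1/2}
\le2^{\rho\kappa\theta n}\,2^{-\rho C_n}\le2^{4\kappa\rho^2n-\rho nC}.
\]
The second step uses Jensen's inequality for $\Gamma$ and \eqref{eq:rhc1} for $\sqrt{f_\vx}$. The third uses $\theta\le4\rho$ and \eqref{eq:Cn}. Since $\min\{1,t\}\le t^\rho$, the left side of \eqref{eq:g2} is at most $2^{4\kappa\rho^2n-\rho\Delta n}=2^{-\Delta^2n/(16\kappa)}$.
\end{IEEEproof}

\section{Encoding}\label{sec:enc}
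A codeword consists of $M$ blocks of length $n$, separated by guard bands. Each guard band carries a label, and the labels let the decoder recover the positions of most blocks. All overheads are governed by one small parameter $\eta\le1/80$, which will be proportional to $\eps$.

\subsection{Outer Codes and Labels}\label{sec:outer}
Guruswami and Indyk~\cite{GI} construct, for any rate $R\in(0,1)$ and any small $\xi>0$, explicit codes over a constant-size alphabet that are encoded in linear time and decoded in linear time from a fraction $(1-R-\xi)/2$ of errors. Interleaving, grouping, and padding symbols adjusts the alphabet and the length at an arbitrarily small cost in rate. We use their theorem in the resulting form:
\begin{quote}
For every $0<\delta\le1/4$ there is $b_0$ such that, for all $b,M\ge b_0$, there is an explicit code of length $M$ over $\{0,1\}^b$ with rate at least $1-3\delta$. It is encoded, and decoded from $\delta M$ errors, in time $O_\delta(bM)$.
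\end{quote}

The labels are supplied by the following lemma, which builds on the self-matching property of synchronization strings~\cite{HS}. Its implied constants are absolute.

\begin{lemm}\label{lem:index}
Let $0<\eta\le1/80$. There is an alphabet $\Sigma$ of size $\eta^{-O(1)}$ such that, for every $M\ge\eta^{-O(1)}$, there are a string $\sigma\in\Sigma^M$ and an algorithm with the following property. Suppose that $\tau$ is obtained from $\sigma$ by $k$ deletions and insertions in total. Given $\tau$, the algorithm assigns an index to each of its symbols, and all but $43k+7\eta M$ of the surviving symbols receive their original index. Computing $\sigma$ and running the algorithm take time $O((M+|\tau|)\log(1/\eta))$.
\end{lemm}
\begin{IEEEproof}
See the Appendix.
\end{IEEEproof}

\subsection{Guard Bands}\label{sec:guard}
Let $h$ be a length parameter, and let $g$ be the metric of Lemma~\ref{lem:metric} for length $h$ and $\Delta=C/2$. For each label $\lambda\in\Sigma$, independently draw a \emph{marker} $\vX_\lambda\sim\mu_h$. Fix a rational number $0<\omega\le C/2$ and define the detection set
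\[
D_\lambda=\{\vy:1\le|\vy|\le Bh,\ g(\vX_\lambda,\vy)\ge2^{\omega h}\}.
\]
A \emph{spacer} consists of $\lceil Bh/\beta\rceil$ copies of a fixed letter. The guard band $G(\lambda)$ is a spacer, followed by $\vX_\lambda$, followed by another spacer. Its length is $\bar h=O(h)$. We require that
\begin{equation}\label{eq:d}
B\bar h\le d\triangleq\lfloor\beta n\rfloor,
\end{equation}
which implies $2\bar h\le n$.

Given blocks $\vx(1),\dots,\vx(M)\in\cX^n$, where $M=\lfloor(N-\bar h)/(n+\bar h)\rfloor$, the transmitted word is
\begin{equation}\label{eq:word}
G(\sigma_1)\odot\vx(1)\odot G(\sigma_2)\odot\cdots\odot\vx(M)\odot G(\sigma_{M+1}),
\end{equation}
padded to length $N$ with fewer than $2n$ fixed letters. The label $\sigma_{M+1}$ is arbitrary.

\emph{Frame} $j$ is $G(\sigma_j)\odot\vx(j)\odot G(\sigma_{j+1})$. Frames whose indices have the same parity are disjoint. The output of a frame consists of seven pieces,
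\[
\vs_1\odot\vm_1\odot\vs_2\odot\vp\odot\vs_3\odot\vm_2\odot\vs_4,
\]
where the $\vs_i$ come from spacers, the $\vm_i$ from markers, and $\vp$ from the block. The frame is \emph{clean} if the following hold.
\begin{enumerate}
\item[(C1)] The length of each piece is between $\beta$ and $B$ times the length of its input.
\item[(C2)] Each $\vm_i$ belongs to the detection set of its own label.
\item[(C3)] For every $\lambda$, each substring of the frame's output that belongs to $D_\lambda$ overlaps a piece $\vm_i$ whose label is $\lambda$.
\end{enumerate}
Under (C1), the output has length at most $\ell\triangleq2Bn$, so it has at most $\ell^2$ substrings.

\begin{lemm}\label{lem:guard}
Fix a block and two labels. The probability, over the markers and the noise, that the frame is not clean is at most $A_0|\Sigma|n^22^{-c_1h}$.
\end{lemm}
\begin{IEEEproof}
By \eqref{eq:len}, condition (C1) fails with probability $2^{-\Omega(h)}$, up to a constant factor. By \eqref{eq:g2}, a marker and its output have metric below $2^{\omega h}$ with probability $2^{-\Omega(h)}$. This handles (C2).

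For (C3), fix $\lambda$ and condition on all pieces other than the outputs of markers labeled $\lambda$. These pieces are independent of $\vX_\lambda$. If they satisfy (C1), at most $\ell^2$ substrings avoid the markers labeled $\lambda$. By \eqref{eq:g1}, each of them belongs to $D_\lambda$ with probability at most $2^{-\omega h}$. Sum over $\lambda$.
\end{IEEEproof}

\subsection{The Inner Code}
Take $\eta=C2^{-K-1}$ for an integer $K\ge1$, and $h=\lceil\eta n\rceil$. Then \eqref{eq:d} holds if $\eta$ is small and $n$ is large. For $1\le k\le K$, put
\[
\Delta_k=2^k\eta,\qquad b_k=\lfloor n\Delta_k\rfloor-1,
\]
and note that $\sum_{i\ge k}\Delta_i=C-\Delta_k$. Let $g_k$ be the metric of Lemma~\ref{lem:metric} for length $n$ and gap $\Delta_k$.

An inner code maps each tuple $u=(u_1,\dots,u_K)$, with $u_k\in\{0,1\}^{b_k}$, to a block $\psi(u)\in\cX^n$. A frame carrying $\psi(u)$ is \emph{$k$-confusing} if it satisfies (C1) and
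\[
g_k(\psi(u'),\vw)\ge g_k(\psi(u),\vp)
\]
for some substring $\vw$ of its output and some $u'\ne u$ that agrees with $u$ in the first $k-1$ entries.

\begin{lemm}\label{lem:inner}
For all $n$ large enough in terms of $\eta$, there are markers and an inner code with the following property. For every $u$ and every pair of labels, the frame is not clean with probability at most $2^{-c_1\eta n/2}$. For each $k$, it is $k$-confusing with probability at most $2^{-c_0\Delta_k^2n/2}$.
\end{lemm}
\begin{IEEEproof}
Take a tree of depth $K$ with branching $2^{b_k+1}$ at level $k$. Give its leaves independent blocks with law $\mu_n$, and draw the markers independently of them.

Fix a leaf and a pair of labels. At most $2^{n(C-\Delta_k)}$ leaves share its first $k-1$ branches. The blocks at the other leaves are independent of the frame's output. By \eqref{eq:g1}, a union bound, and \eqref{eq:g2}, the frame is $k$-confusing with probability at most $\ell^22^{-c_0\Delta_k^2n}$, averaged over all random choices.

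Call a leaf bad if it violates one of the stated bounds for some pair of labels. The quantities $|\Sigma|$ and $K$ do not depend on $n$. So the preceding estimate, Lemma~\ref{lem:guard}, and Markov's inequality show that a leaf is bad with probability $o(1)$ as $n\to\infty$.

Call an internal node bad if more than half of its children are bad. Applying Markov's inequality at each level, the root is bad with probability at most $2^K\cdot o(1)<1$. Fix an outcome in which it is not bad. Starting at the root, keep exactly half of the children of each kept node, choosing children that are not bad. Removing leaves cannot make a frame confusing, so the kept leaves form the required code.
\end{IEEEproof}

To encode, split the message into $K$ parts. Encode part $k$ with an outer code of length $M$ over $\{0,1\}^{b_k}$ that corrects a fraction
\[
\delta_k=4^{-k-1}+A_1\eta
\]
of errors. Here $A_1$ is the constant in Lemma~\ref{lem:parse} below, and $\delta_k\le1/4$ for small $\eta$. Let $u_k(j)$ be the $j$th symbol of this outer codeword. Set $\vx(j)=\psi(u_1(j),\dots,u_K(j))$ and transmit \eqref{eq:word}.

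\section{Decoding}\label{sec:dec}
The decoder first parses the received word into $M$ slots, and then decodes the $K$ levels in order. It declares failure if the received word is longer than $BN$.

\subsection{Parsing}
Parsing has four steps.
\begin{enumerate}
\item A position of the received word is a \emph{hit} if a string of some $D_\lambda$ ends there. The hit is labeled with the first such $\lambda$.
\item A hit is an \emph{anchor} if none of the preceding $d$ positions is a hit.
\item The string after an anchor, up to and including the next anchor, is a \emph{view}. It takes the label of its left anchor.
\item The algorithm of Lemma~\ref{lem:index} is run on the labels of the views. Each view is written into the slot with its assigned index, overwriting any earlier content.
\end{enumerate}

The next lemma shows that the damage to the slots is only a constant times the number of frames that are not clean. It makes no assumption on the contents of the blocks.

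\begin{lemm}\label{lem:parse}
Assume \eqref{eq:d}, and let $M\ge2/\eta$ be large enough for Lemma~\ref{lem:index}. Suppose that
\begin{enumerate}
\item[(P1)] at most $\eta M$ frames are not clean, and
\item[(P2)] any set of at most $3\eta M$ frames, together with the padding, produces at most $7B\eta Mn$ output symbols.
\end{enumerate}
Then, for all but $A_1\eta M$ indices $j$, frame $j$ is clean and slot $j$ contains the part of its output from just after the first hit in $\vm_1$ up to the first hit in $\vm_2$.
\end{lemm}
\begin{IEEEproof}
Consider a clean frame. Each spacer output has length at least $Bh$. Hence a detected string that ends in the frame's output after $\vs_1$ lies entirely within that output. By (C3), it overlaps $\vm_1$ or $\vm_2$. It therefore ends in $\vm_1\odot\vs_2$ or in $\vm_2\odot\vs_4$.

Thus $\vp\odot\vs_3$, which has length at least $d$, contains no hit. By (C2), $\vm_2$ contains a hit. The first such hit is an anchor, and it has the correct label by (C3). By \eqref{eq:d}, there is no other anchor in $\vm_2\odot\vs_4$.

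Call block $j$ \emph{good} if $1<j<M$ and frames $j-1$ and $j$ are clean. Applying the preceding paragraph to both frames shows that the first hits in the two markers of frame $j$ are consecutive anchors. So a good block yields the view described in the lemma, with label $\sigma_j$. By (P1), at most $2\eta M+2\le3\eta M$ blocks are not good.

Every other view is covered by the outputs of the padding and of the frames whose blocks are not good. Views are disjoint and longer than $d$. By (P2), there are at most $7B\eta Mn/d=O(\eta M)$ such views.

The sequence of view labels is therefore obtained from $\sigma$ by $O(\eta M)$ deletions and insertions, with the good blocks as survivors. By Lemma~\ref{lem:index}, only $O(\eta M)$ good blocks receive a wrong index. Each of these, and each inserted view, can overwrite only one slot.
\end{IEEEproof}

\subsection{Multistage Decoding}
Suppose that levels $1,\dots,k-1$ have been decoded. For slot $j$, consider all tuples $u'$ whose first $k-1$ entries are the decoded ones. Choose the tuple that maximizes
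\[
\max\{g_k(\psi(u'),\vw):\vw\text{ is a substring of the view in slot }j\},
\]
and take $u'_k$ as the estimate of $u_k(j)$. If the slot is empty or its view is longer than $\ell$, take an arbitrary estimate. Decode the $k$th outer code from these $M$ estimates, and re-encode to obtain all the $u_k(j)$.

\begin{IEEEproof}[Proof of Theorem~\ref{th:main}]
Choose $K$ so that $\eps/(2A_2)\le\eta\le\eps/A_2$, where $A_2$ is a large constant. Then choose $n$ large in terms of $\eta$. We first treat $N\ge N_1$, where $N_1$ is large in terms of $\eta$ and $n$.

\emph{Rate.} We have $\sum_kb_k\ge n(C-2\eta)-2K$ and
\[
\sum_k\delta_kb_k\le n\sum_k(4^{-k-1}+A_1\eta)2^k\eta\le n\eta(1/4+A_1C).
\]
The message therefore has at least $Mn(C-O(\eta))$ bits. Since $\bar h=O(\eta n)$, we have $Mn\ge N(1-O(\eta))$. So the rate is $C-O(\eta)$, which is at least $C-\eps$ if $A_2$ is large.

\emph{Error probability.} Suppose that (P1) and (P2) hold, and that for each $k$ at most $4^{-k-1}M$ frames are $k$-confusing. Suppose inductively that levels $1,\dots,k-1$ are decoded correctly. A view as in Lemma~\ref{lem:parse} contains $\vp$ and is contained in the output of its frame. It therefore gives the correct estimate unless that frame is $k$-confusing. At most $\delta_kM$ estimates are wrong, so level $k$ is decoded correctly too.

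Now fix the message. Suppose that each frame has some property with probability at most $\pi$. If more than $tM$ frames have it, then more than $tM/2$ frames of one parity have it. Those frames are independent, so this happens with probability at most $2^{M+1}\pi^{tM/2}$. By Lemma~\ref{lem:inner}, condition (P1) fails with probability at most $2^{M+1}2^{-c_1\eta^2nM/4}$. Likewise, level $k$ has too many confusing frames with probability at most
\[
2^{M+1}2^{-c_0\Delta_k^24^{-k-1}nM/4}=2^{M+1}2^{-c_0\eta^2nM/16}.
\]
Each set in (P2) involves at most $7\eta Mn$ input letters. By \eqref{eq:len}, condition (P2) fails with probability at most $2^{M-7\eta Mn}$, and the received word is too long with probability at most $2^{-N}$. For $n$ large in terms of $\eta$, these bounds sum to $2^{-\Omega(\eta^2N)}=2^{-\Omega(\eps^2N)}$.

\emph{Complexity.} The quantities $n$, $h$, $K$, and $|\Sigma|$ do not depend on $N$. So inner encoding, the detection of hits, and inner decoding use fixed finite tables. The outer codes and the algorithm of Lemma~\ref{lem:index} run in linear time.

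\emph{Short lengths.} For $N<N_1$, the whole code is stored as a table. Apply Lemma~\ref{lem:metric} with length $N$ and $\Delta=\eps$. Draw $2\lceil2^{N(C-\eps)}\rceil$ codewords from $\mu_N$, and decode by maximizing $g$. By \eqref{eq:g1} and \eqref{eq:g2}, the expected average error probability is at most $4t$, where $t=2^{-c_0\eps^2N}$. We may assume that $c_0C^2\le1$. Keeping the better half of a suitable code, and rejecting outputs longer than $BN$, gives maximal error probability at most $\min\{1,9t\}\le2t^{1/4}$.
\end{IEEEproof}

\section{Converse}\label{sec:conv}
The idea is that a code with a very small error probability would still work on a channel with slightly more deletions, and that channel has a smaller capacity.

\begin{IEEEproof}[Proof of Theorem~\ref{th:conv}]
Put $t=2\eps/C\le1/2$. Let $W'$ delete each input letter with probability $t$ and otherwise act as $W$. It satisfies \eqref{eq:ass} with $(1+p)/2$ in place of $p$. So Lemma~\ref{lem:edit} applies to $W'$ with constants independent of $t$.

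Let $C'_N$ be the analogue of $C_N$ for $W'$. The positions of the additional deletions are independent of the input, so revealing them cannot decrease the mutual information. By \eqref{eq:Cn},
\[
C'_N\le(1-t)NC+O(\log N)=N(C-2\eps)+O(\log N).
\]

Take a code with at least $2^{N(C-\eps)}$ messages and disjoint decoding sets $D_i$. Let $P_e$ and $P_e'$ be its average error probabilities over $W$ and $W'$. Suppose that $P'_e\le1/4$. Then at least half of the messages are decoded correctly over $W'$ with probability at least $1/2$. Let $J$ be uniform on these messages, and let $\vY$ be the output of $W'$.

Take $\theta=N^{-1/2}$. The functions $R_\theta1_{D_i}$ sum to at most one. Hence \eqref{eq:edit} and \eqref{eq:rhc2}, applied to each message, give
\[
H(J|\vY)\le-\E\log R_\theta1_{D_J}(\vY)\le\E\log\Gamma-2\,\E\log T_\theta1_{D_J}\le\kappa\theta N+2/\theta .
\]
It follows that $N(C-\eps)-1\le H(J)\le C'_N+O(\sqrt N)$. This is impossible if $\eps\ge A_3/\sqrt N$ for a large constant $A_3$. For such $\eps$ we therefore have $P'_e>1/4$.

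Let $p_0=\min_xW(\varnothing|x)>0$. For every letter $x$, we have $\sum_zW'(z|x)^2/W(z|x)\le1+t^2/p_0$. The Cauchy--Schwarz inequality, applied to the joint law of the message and $(Z_1,\dots,Z_N)$, gives $(P'_e)^2\le P_e(1+t^2/p_0)^N$. Thus
\[
P_e\ge\tfrac1{16}\exp\bigl(-4\eps^2N/(p_0C^2)\bigr).
\]
If $\eps<A_3/\sqrt N$, the code has rate at least $C-A_3/\sqrt N$. The same bound with $A_3/\sqrt N$ in place of $\eps$ then shows that $P_e$ exceeds a positive constant.
\end{IEEEproof}

\section{Polar Inner Codes}\label{sec:polar}
We prove Theorem~\ref{th:polar} by keeping \eqref{eq:word} and its parsing, and replacing the tables by a polar transform and a trellis. Polarizing across sub-blocks, one position at a time, is an idea from~\cite{GNS}; it is applied to IDS channels in~\cite{WSW}. The trellis recursion is that of~\cite{TPFV}.

A hidden-Markov process is specified by transition probabilities $P(s',x|s)$ and a stationary law on the states. Take $B$ to be at least the largest output length of a letter, so that (P2) always holds. Put $\gamma=\eps/(A_4\log N)$ for a large constant $A_4$, and $\eta=2\gamma$.

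\subsection{Encoding}
\emph{Sub-blocks.} Put $n_0=\lceil\gamma^{-3}\rceil$. By stationarity and subadditivity, $n_0$ consecutive letters of the process have mutual information at least $n_0I$ with their output.

Generate the initial state and each of the $n_0$ transitions from $b=\lceil\log(S|\cX|n_0^3)\rceil$ uniform bits, by rounding cumulative probabilities to multiples of $2^{-b}$. This changes the law of the letters by $O(n_0^{-2})$ in total variation, and the mutual information by $O(1)$. We obtain a map from $m=(n_0+1)b$ uniform bits to a sub-block of $n_0$ letters. These bits have mutual information at least $n_0I-O(1)$ with the output.

\emph{Blocks.} Let $n_1$ be a power of two, and $n=n_0n_1$. Arrange $U\in\{0,1\}^{mn_1}$ in $m$ rows of length $n_1$, and apply Ar\i kan's transform~\cite{Ari} to each row. Map each column to a sub-block, and concatenate the sub-blocks to form $\vx(U)\in\cX^n$.

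For uniform $U$, indexed row by row, let $\vY_1,\dots,\vY_{n_1}$ be the outputs of the sub-blocks and put $H_i=H(U_i|U_1^{i-1},\vY_1,\dots,\vY_{n_1})$. Within a row, these are the synthetic-channel entropies of a memoryless binary-input channel with uniform input. The output of that channel is a sub-block output together with the earlier bits of its column. Adding a known uniform bit to the input makes the channel symmetric without changing the entropies.

Guruswami and Xia~\cite{GX} prove that, for every symmetric binary-input channel, the mean of $\sqrt{H(1-H)}$ over the $n_1$ synthetic channels is at most $n_1^{-\alpha}$, where $\alpha>0$ is an absolute constant. Hence
\begin{equation}\label{eq:pol}
\sum_i(1-H_i)\ge nI-O(n_1),\qquad\sum_iH_i(1-H_i)\le mn_1^{1-\alpha}.
\end{equation}
Take the least $n_1$ with $bn_1^{-\alpha}\le\gamma^2$.

\emph{Markers.} We need a marker metric that is easy to compute. By \eqref{eq:Cn}, we can fix a constant $h_0$ and a rational input law on $\cX^{h_0}$ whose mutual information is at least $\frac34Ch_0+\log(Bh_0+1)$. Let $f$ be its likelihood ratio, defined as in Lemma~\ref{lem:metric}. A marker consists of $k=h/h_0$ independent words $\vx_1,\dots,\vx_k$ from this law. Put
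\[
g(\vx,\vy)=(Bh_0+1)^{-k}\sum\prod_{i=1}^kf_{\vx_i}(\vy_i),
\]
where the sum is over all ways to cut $\vy$ into $k$ pieces of length at most $Bh_0$.

This metric is computable by dynamic programming and satisfies \eqref{eq:g1}. Keeping only the true cut and applying Hoeffding's inequality shows that $g(\vX,\vY)<2^{\omega h}$ has probability $2^{-\Omega(h)}$. The proof of Lemma~\ref{lem:guard} uses no other properties of $g$. So we can choose $h=\Theta(\log(n/\gamma))$ to make the bound of that lemma at most $\gamma/100$. Then $\bar h=O(\gamma^2n)$, and \eqref{eq:d} holds.

\subsection{Decoding}
The decoder models a view as the output of a block with arbitrary strings on both sides. Put $\pi(\vv)=\frac12(2|\cY|)^{-|\vv|}$, and define a probability distribution by
\[
\tilde P(u,\vv)=2^{-mn_1}\sum_{\vv=\vv_1\odot\vv_2\odot\vv_3}\pi(\vv_1)\,W_n(\vv_2|\vx(u))\,\pi(\vv_3).
\]
Given $u_1^{i-1}$ and a view $\vv$ of length at most $\ell$, it estimates $u_i$ by maximizing $\tilde P(u_i|u_1^{i-1},\vv)$.

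This takes $(Sn)^{O(1)}$ operations. Indeed, for column $j$ and a bit $e$, form a matrix $F_j(e)$ indexed by pairs of positions in $\vv$. Its entry is the probability that a uniform column matches the completed rows, has $e$ in the current row, and produces the substring between those positions. A forward recursion over states and output positions computes these entries. Then $\tilde P(u_1^i,\vv)$ is a known linear function of $\sum F_1(e_1)\cdots F_{n_1}(e_{n_1})$, where the sum is over the transformed rows consistent with $u_1^i$. Ar\i kan's successive-cancellation recursion computes this sum with matrices in place of scalars, because it only multiplies terms from adjacent intervals of columns.

\begin{IEEEproof}[Proof of Theorem~\ref{th:polar}]
Draw the markers. By Markov's inequality, with probability at least $0.99$ they have the following property: with uniform $U$ in every block, the expected fraction of frames that are not clean is at most $\gamma$. Fix such markers.

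Consider a frame with a uniformly random index and uniform $U$, and let $\vY$ be the output of its block. In the output of each guard band, taken by itself, find the first hit inside the marker output. Let $\vY_{\rm left}$ be the part of the left guard output after this hit, and $\vY_{\rm right}$ the part of the right guard output up to this hit. Take the empty string if there is no such hit. Put
\[
\mathbf V=\vY_{\rm left}\odot\vY\odot\vY_{\rm right}.
\]
For a clean frame, this is the view described in Lemma~\ref{lem:parse}. As in the padded channel of~\cite{PT}, the two pads are independent of the block and its output. They have length $O(h)$.

Let $L_i=-\E\log\tilde P(U_i|U_1^{i-1},\mathbf V)$. By Gibbs' inequality and data processing, $L_i\ge H_i$. Also, $\E\log\tilde P(\mathbf V)\le-H(\mathbf V)\le-H(\vY)$. Keeping only the true cut in the definition of $\tilde P$, we get
\begin{align*}
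\sum_iL_i&=-\E\log\tilde P(U,\mathbf V)+\E\log\tilde P(\mathbf V)\\
&\le H(U,\vY)+O(h)-H(\vY)\le\sum_iH_i+O(n_1\log n_0+h).
\end{align*}
The last step reveals the output lengths of the sub-blocks.

Let $p_i$ be the probability that the estimate of $U_i$ from $(U_1^{i-1},\mathbf V)$ is wrong. A wrong estimate incurs a log-loss of at least one, so $p_i\le L_i$. Thus $p_i\le\gamma$ whenever $H_i\le\gamma/2$ and $L_i-H_i\le\gamma/2$. An index with $H_i>\gamma/2$ has $1-H_i\le2H_i(1-H_i)/\gamma$. By \eqref{eq:pol} and the bound on $\sum_i(L_i-H_i)$, the number of indices with $p_i\le\gamma$ is at least
\[
nI-O(n_1)-O(\gamma^{-1})\bigl(mn_1^{1-\alpha}+n_1\log n_0+h\bigr)\ge n(I-O(\gamma)).
\]
Estimate all the $p_i$ to within $\gamma/2$ by sampling, with overall failure probability at most $0.01$. Keep the indices whose estimate is at most $3\gamma/2$. These include every index with $p_i\le\gamma$, and all of them have $p_i\le2\gamma$.

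Put $w=\lceil\log N\rceil$. For each kept index $i$, fill the bits $U_i$ of the $M$ blocks with a Reed--Solomon codeword of length $\lfloor M/w\rfloor$ over $\mathbb F_{2^w}$ that corrects $(2A_1+3)\gamma M$ errors. Set all remaining bits to zero. Finally, add a uniformly drawn string to all these bits, and make that string part of the code. The rate is $I-O(\gamma w)$, which is at least $I-\eps$ for large $A_4$.

The decoder parses as before and treats the indices $i$ in order. For each kept index, it estimates the bit in every slot and then applies the Reed--Solomon decoder.

Averaged over the added string, the vectors $U$ of different blocks are independent and uniform, whatever the message. Apply Hoeffding's inequality to the even and odd frames separately. Except with probability $O(mn_1)2^{-\Omega(\gamma^2M)}$, condition (P1) holds and each kept index is estimated wrongly from $(U_1^{i-1},\mathbf V)$ in at most $3\gamma M$ frames. In that case, Lemma~\ref{lem:parse} and induction on $i$ show that every Reed--Solomon decoder succeeds. By Markov's inequality, with probability at least $0.99$ the added string gives a code whose average error probability is at most $100$ times this bound.

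The quantities $n$, $m$, $|\Sigma|$, and $1/\gamma$ are polynomial in $\log(SN)/\eps$. So, for large $A$, the condition $N\ge\Lambda$ makes $M$ large enough for Lemma~\ref{lem:parse}, and the error bound is at most $2^{-N/\Lambda}$. Reed--Solomon codes are encoded and decoded in quasi-linear time, and every other step costs $(S\Lambda)^{O(1)}$ operations per letter.
\end{IEEEproof}

\appendix
\subsection{Proof of Lemma~\ref{lem:rhc}}
Write $T=T_\theta$. First let $n=1$, and normalize so that $\E F=1$. Then $TF=\phi(F)$, where $\phi(u)=(1-\theta)u+\theta$. We claim that, for all $u>0$,
\begin{equation}\label{eq:one}
\phi(u)^{-r}\le1-r\ln u+r\theta(u-1).
\end{equation}
Equality holds at $u=1$. The derivative of the right side minus the left side is
\[
r\bigl[\theta+(1-\theta)\phi(u)^{-1/(1-\theta)}-1/u\bigr].
\]
For $u\ge1$, the inequality of arithmetic and geometric means shows that the bracket is at least $1/\phi(u)-1/u\ge0$. For $u\le1$, the same inequality gives $\phi(u)\ge u^{1-\theta}$, so the bracket is at most $\theta-\theta/u\le0$. This proves \eqref{eq:one}. Taking expectations gives $\E(TF)^{-r}\le1-r\E\ln F\le\exp(-r\E\ln F)$, which is \eqref{eq:rhc1}.

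For general $n$, let $F'$ be the result of applying the resampling operator to the first $n-1$ coordinates of $F$. Let $\E'$ and $\E_n$ average over those coordinates and over the last one. Then
\[
\E(TF)^{-r}\le\E'\exp\bigl(\E_n\ln (F')^{-r}\bigr)\le\exp\bigl(\E_n\ln\E'(F')^{-r}\bigr)\le\exp(-r\E\ln F).
\]
The three steps use the case $n=1$, H\"older's inequality, and induction.

For \eqref{eq:rhc2}, take $F=1/T1_D$. It is bounded, since $T1_D\ge\theta^n\Pr(D)$. The operator $T$ is self-adjoint, so $\E[1_D\,TF]=\E[F\,T1_D]=1$. By H\"older's inequality and \eqref{eq:rhc1},
\[
\Pr(D)\le\bigl(\E[1_D\,TF]\bigr)^\theta\bigl(\E(TF)^{-r}\bigr)^{1-\theta}\le2^{\theta\,\E\log T1_D}.
\]

\subsection{Proof of Lemma~\ref{lem:edit}}
\emph{The channel $R_\theta$.} Let $\vy$ have length $m$. A \emph{script} $s$ assigns a finite list of pairs $(x,b)\in\cX\times\{0,1,2,\dots\}$ to each $v\in\{0,\dots,m\}$. To apply it, do the following for each pair $(x,b)$ in the list at $v$: insert a fresh draw from $W(\cdot|x)$ into the gap after $y_v$, and delete those of the original symbols $y_{v+1},\dots,y_{v+b}$ that exist. Insertions into the same gap appear in list order. Call the resulting random string $\vy^s$.

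The channel $R_\theta$ applies a random script with law $P_0$. Under $P_0$ the lists are independent, and the list $(x_1,b_1),\dots,(x_k,b_k)$ has probability
\begin{equation}\label{eq:list}
(1-\theta)\prod_{i=1}^k\frac{\theta}{|\cX|(b_i+1)(b_i+2)}.
\end{equation}

\emph{Resampling as a script.} Fix $\vx$ and $Z$, with concatenation $\vy$. Put $v_i=|Z_1|+\dots+|Z_{i-1}|$. For $i=1,\dots,n$, independently with probability $\theta$, append $(x_i,|Z_i|)$ to the list at $v_i$. Call the law of this script $P_Z$. Applying the script has exactly the effect of resampling the chosen $Z_i$. So, by the inequalities of Jensen and Cauchy--Schwarz,
\[
T_\theta\sqrt f\,(Z)\le\sum_sP_Z(s)\sqrt{\E f(\vy^s)}\le\sqrt{\Gamma\cdot R_\theta f(\vy)},
\qquad\Gamma\triangleq\sum_s\frac{P_Z(s)^2}{P_0(s)}.
\]
This is \eqref{eq:edit}. It remains to bound $\E\Gamma$.

\emph{Bounding $\Gamma$.} Group together the indices $i$ with the same value of $v_i$. A group is an interval in which every $Z_i$ is empty, except possibly the last. Both $P_Z$ and $P_0$ are products over lists. Hence $\Gamma$ is $(1-\theta)^{-(m+1)}$ times a product of one factor per group.

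Consider a group of $j$ indices whose output has length $b$. The empty list contributes at most $1$ to its factor. Under $P_Z$, its lists of length $k\ge1$ have total probability at most $\binom jk\theta^k$. In each such list, all second entries are zero except at most one, which equals $b$. So the product in \eqref{eq:list} is at least $(\theta/(2|\cX|))^k(b+2)^{-2}$. With $w=2|\cX|\theta$, the factor is therefore at most
\[
1+(b+2)^2\sum_{k\ge1}\binom jk^2w^k\le1+(b+2)^2j^2w(1+\sqrt w)^{2j}\le1+\theta\Xi,
\]
where $\Xi=2|\cX|(b+2)^2j^2e^{2j\sqrt w}$. The first step uses $\binom jk\le j\binom j{k-1}$.

For $\theta\le1/2$ we have $(1-\theta)^{-1}\le e^{2\theta}$, and $m$ is the sum of $b$ over the groups. Since $2b\le\Xi$, we also have $e^{2\theta b}(1+\theta\Xi)\le1+2\theta\Xi e^{2\theta b}$. Thus
\[
\Gamma\le e^{2\theta}\prod_{\text{groups}}\bigl(1+2\theta\,\Xi\, e^{2\theta b}\bigr).
\]

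Reveal the groups from left to right. Given the earlier groups, the next one has parameters $(j,b)$ with probability at most $p^{j-1}2^{1-ab}$, by \eqref{eq:ass}. Choose $\theta_0$ so that $pe^{2\sqrt{2|\cX|\theta_0}}<1$ and $e^{2\theta_0}<2^a$. Then, for $\theta\le\theta_0$, the conditional expectation of $2\Xi e^{2\theta b}$ is at most a constant $\kappa'$ that depends only on $|\cX|$, $a$, and $p$. There are at most $n$ groups, so
\[
\E\Gamma\le e^{2\theta}(1+\kappa'\theta)^n\le2^{\kappa\theta n},\qquad\kappa=(2+\kappa')\log e .
\]

\subsection{Proof of Lemma~\ref{lem:index}}
\emph{The labels.} Put $q=\lceil8/\eta^2\rceil$ and $L=\lfloor\frac12\log_qM\rfloor$. A \emph{self-matching} of $\vw\in\{1,\dots,q\}^L$ is a list of pairs $(i,i')$, increasing in both coordinates, with $i\ne i'$ and $w_i=w_{i'}$. As in~\cite{HS}, some $\vw$ has only self-matchings of size less than $\eta L$.

To see this, put $m=\lceil\eta L\rceil$. An increasing list of $m$ pairs with $i\ne i'$ forms a union of disjoint paths. It is therefore a self-matching of a uniform $\vw$ with probability $q^{-m}$. There are at most $\binom Lm^2\le(e/\eta)^{2m}<q^m$ such lists. Since $q^L\le\sqrt M$, a suitable $\vw$ can be found by exhaustive search in time $O(M)$.

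Take a code $\mathrm{Enc}$ of length $L$ from Section~\ref{sec:outer}, with $\delta=1/4$ and symbols of $\max\{b_0,\lceil16\log q\rceil\}$ bits. It has at least $M$ codewords and corrects $L/4$ errors. The conditions $L\ge b_0$ and $L\le\eta M$ hold for $M\ge\eta^{-O(1)}$.

Put $J=\lceil1/\eta\rceil$. Write each index uniquely as $j=(uJ+r)L+t$, with $u\ge0$, $0\le r<J$, and $1\le t\le L$. Define
\[
\sigma_j=(w_t,\ r,\ \mathrm{Enc}(u)_t).
\]

\emph{The algorithm.} Cut $\tau$ into windows of length $L$, and treat each complete window as follows.
\begin{enumerate}
\item Find a longest common subsequence of its first components and $\vw\odot\vw\odot\vw$. Give each matched symbol the estimate $\hat t\in\{1,\dots,L\}$, equal modulo $L$ to the position of its partner.
\item Write the third component of each matched symbol into coordinate $\hat t$ of a word of length $L$. Decode this word to get $\hat u$.
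\item Assign each matched symbol the index determined by $\hat u$, its second component, and $\hat t$.
\end{enumerate}
All other symbols receive arbitrary indices. Step 1 is a lookup in a table with $q^L\le\sqrt M$ entries, which is built in time $O(M)$. Each window then takes time $O(L\log q)$.

\emph{Analysis.} For a window, let $k'$ count its inserted symbols together with the symbols deleted between its first and last survivors. These numbers sum to at most $k$. Call the window \emph{regular} if it is complete, $k'\le L/40$, and all its survivors have the same $u$.

Windows with $k'>L/40$ contain at most $40k$ symbols. Each boundary between consecutive values of $u$ is straddled by at most one window, so such windows contain at most $M/J\le\eta M$ symbols. The incomplete window contains at most $\eta M$ symbols.

Consider a regular window. It has at least $L-k'$ survivors, and their indices lie in an interval of length at most $L+k'\le2L$. They therefore form a common subsequence with $\vw\odot\vw\odot\vw$. Hence the subsequence found in step 1 has length at least $L-k'$, and at least $L-2k'$ symbols belong to both subsequences.

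Each such symbol has two partners in $\vw\odot\vw\odot\vw$, and both partners increase with its position. Sort the symbols with $\hat t\ne t$ by the two copies of $\vw$ that contain their partners. By monotonicity there are at most five classes, and each class gives a self-matching of $\vw$. So all but $2k'+5\eta L$ symbols of the window are survivors with $\hat t=t$.

At most $k'$ of these survivors repeat a value of $t$. They therefore write correct entries into at least $L-3k'-5\eta L$ coordinates. The other symbols overwrite at most $2k'+5\eta L$ coordinates. The word thus has at most $5k'+10\eta L\le L/4$ errors, and $\hat u=u$.

Consequently, at most $2k'+5\eta L$ symbols of a regular window receive a wrong index. Since $|\tau|\le M+k$, the total number of wrongly indexed survivors is at most
\[
40k+2\eta M+2k+5\eta(M+k)\le43k+7\eta M .
\]

\begin{thebibliography}{99}
\bibitem{Dob} R. L. Dobrushin, ``Shannon's theorems for channels with synchronization errors,'' \emph{Problemy Peredachi Informatsii}, vol.~3, no.~4, pp.~18--36, 1967.
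\bibitem{TPFV} I. Tal, H. D. Pfister, A. Fazeli, and A. Vardy, ``Polar codes for the deletion channel: Weak and strong polarization,'' \emph{IEEE Trans. Inform. Theory}, vol.~68, 2022, arXiv:1904.13385.
\bibitem{PT} H. D. Pfister and I. Tal, ``Polar codes for channels with insertions, deletions, and substitutions,'' in \emph{Proc. IEEE ISIT}, 2021, arXiv:2102.02155.
\bibitem{AT} D. Arava and I. Tal, ``Stronger polarization for the deletion channel,'' in \emph{Proc. IEEE ISIT}, 2023.
\bibitem{Rub} I. Rubinstein, ``Explicit and efficient construction of (nearly) optimal rate codes for the BDC and PRC channels,'' arXiv:2111.00261.
\bibitem{PLW} F. Pernice, R. Li, and M. Wootters, ``Efficient near-optimal codes for general repeat channels,'' arXiv:2201.12746.
\bibitem{CR} R. Con and J. Ribeiro, ``Channels with input-correlated synchronization errors,'' arXiv:2504.14087.
\bibitem{MD} R. Morozov and T. M. Duman, ``Simple finite-length achievability and converse bounds for the deletion channel and the insertion channel,'' arXiv:2504.20961.
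\bibitem{MOS} E. Mossel, K. Oleszkiewicz, and A. Sen, ``On reverse hypercontractivity,'' \emph{Geom. Funct. Anal.}, vol.~23, 2013.
\bibitem{LVV} J. Liu, R. van Handel, and S. Verd\'u, ``Second-order converses via reverse hypercontractivity,'' arXiv:1812.10129.
\bibitem{BZ} E. L. Blokh and V. V. Zyablov, \emph{Linear Concatenated Codes}. Moscow: Nauka, 1982.
\bibitem{GI} V. Guruswami and P. Indyk, ``Linear-time encodable/decodable codes with near-optimal rate,'' \emph{IEEE Trans. Inform. Theory}, vol.~51, no.~10, pp.~3393--3400, 2005.
\bibitem{WL} Z. Wang and J. Luo, ``Approaching Blokh-Zyablov error exponent with linear-time encodable/decodable codes,'' \emph{IEEE Commun. Lett.}, vol.~13, 2009.
\bibitem{HS} B. Haeupler and A. Shahrasbi, ``Synchronization strings: Codes for insertions and deletions approaching the Singleton bound,'' arXiv:1704.00807.
\bibitem{HRS} B. Haeupler, A. Rubinstein, and A. Shahrasbi, ``Near-linear time insertion-deletion codes and $(1+\eps)$-approximating edit distance via indexing,'' arXiv:1810.11863.
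\bibitem{Gal} R. G. Gallager, \emph{Information Theory and Reliable Communication}. New York: Wiley, 1968.
\bibitem{GNS} V. Guruswami, P. Nakkiran, and M. Sudan, ``Algorithmic polarization for hidden Markov models,'' in \emph{Proc. ITCS}, 2019.
\bibitem{WSW} T.-H. Wu, J. Swernofsky, and H.-P. Wang, ``Salami slicing trellis for synchronization errors in DNA coding,'' arXiv:2606.28802.
\bibitem{Ari} E. Ar\i kan, ``Channel polarization: A method for constructing capacity-achieving codes for symmetric binary-input memoryless channels,'' \emph{IEEE Trans. Inform. Theory}, vol.~55, no.~7, pp.~3051--3073, 2009.
\bibitem{GX} V. Guruswami and P. Xia, ``Polar codes: Speed of polarization and polynomial gap to capacity,'' arXiv:1304.4321.
\end{thebibliography}
\end{document}
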